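\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,fullpage,times}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\E}{\mathbb E}
\newcommand{\pr}{\mathbb P}
\newcommand{\PHI}{\mathbf\Phi}
\newcommand{\rk}{r_{k\text{-SAT}}}
\newcommand{\rsp}{r_{\mathrm{1RSB}}(k)}
\newcommand{\rot}{\mathtt r}
\newcommand{\y}{\mathtt y}
\newcommand{\cy}{\mathtt c}
\newcommand{\eps}{\varepsilon}
\newcommand{\oeps}{o_\eps(1)}
\newcommand{\cO}{\mathcal O}
\newcommand{\cI}{\mathcal I}
\newcommand{\Po}{\mathrm{Po}}
\newcommand{\Be}{\mathrm{Be}}
\newcommand{\OPT}{\mathrm{OPT}}
\DeclareMathOperator{\logit}{logit}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title{The $k$-SAT threshold for $k\ge 8$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The cavity method of statistical physics predicts the exact satisfiability threshold of random $k$-SAT for every $k\ge3$. Coja-Oghlan and Panagiotou confirmed the prediction up to an error that vanishes as $k\to\infty$, and Ding, Sly and Sun confirmed it exactly for $k$ above an unspecified constant. We prove it for all $k\ge8$, by analyzing the posterior distribution of a planted cover. A separate short argument raises the lower bound on the $3$-SAT threshold from $3.52$ to $32/9$. \hfill MSC: 60C05, 05C80.
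\end{abstract}
\maketitle

\section{Introduction}

Fix $k\ge3$ and a density $r>0$. Let $\PHI$ be a formula with $N$ variables and $M=\lceil rN\rceil$ clauses of length $k$, whose $kM$ literals are independent and uniformly random. An event holds \emph{with high probability} (w.h.p.) if its probability tends to $1$ as $N\to\infty$. Carenini~\cite{Car} recently proved that there is a number $\rk$ such that $\PHI$ is satisfiable w.h.p.\ for $r<\rk$ and unsatisfiable w.h.p.\ for $r>\rk$; see also~\cite{OAI1}.

Physicists have long had a candidate for this number. The one-step replica symmetry breaking (1RSB) cavity method yields a density $\rsp$, defined through a fixed point of the Survey Propagation recursion (Section~\ref{sec:SP}). The conjecture~\cite{MMZ,MPZ} is that
\begin{equation}\label{eq:conj}
\rk=\rsp\qquad\text{for all }k\ge3.
\end{equation}

Coja-Oghlan and Panagiotou~\cite{CP} located the threshold at $2^k\ln2-\frac{1+\ln2}2+\eps_k$ with $|\eps_k|\le2^{-k/2+o(k)}$, which agrees with \eqref{eq:conj} asymptotically. Ding, Sly and Sun~\cite{DSS} proved the equality for $k\ge k_0$. Their constant $k_0$ is not specified, and according to~\cite{AV} even their upper bound, as written, requires $k\ge3269$. Achlioptas and Vorobyev~\cite{AV} have now shown that $\rk\le\rsp$ for all $k\ge3$. To our knowledge, the matching lower bound was not available for any explicit value of $k$.

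\begin{theorem}\label{thm:main}
For every $k\ge8$ we have $\rk=\rsp$.
\end{theorem}

Combined with the enclosures of $\rsp$ in~\cite{AV}, the theorem gives
\[
176.54257<r_{8\text{-SAT}}<176.54261,\qquad r_{9\text{-SAT}}=354.01022\ldots,\qquad r_{10\text{-SAT}}=708.91528818\ldots,
\]
and $-\frac23k^22^{-k}<\eps_k<-\frac1{10}k^22^{-k}$ for all $k\ge10$. For comparison, the explicit lower bound of~\cite{AP} for $k=10$ is $704.94$.

We do not prove \eqref{eq:conj} for $3\le k\le7$. For $k=3$, where the prediction is $4.26678\ldots$, a different argument improves on the lower bound $3.52$ of~\cite{HS,KKL}.

\begin{theorem}\label{thm:three}
We have $r_{3\text{-}\mathrm{SAT}}\ge32/9=3.555\ldots$.
\end{theorem}

The proof of Theorem~\ref{thm:main} replaces the second moment optimization of~\cite{CP,DSS} by an inference problem. We rely on two recent preprints, whose results are stated as Theorems~\ref{thm:AV} and~\ref{thm:Pan}. Section~\ref{sec:related} discusses related work and Section~\ref{sec:outline} outlines the argument.

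\section{Related work}\label{sec:related}

\subsection{The physics perspective}
In the 1RSB picture the solutions near the threshold form clusters, and $\rsp$ is the density at which the entropy of clusters vanishes. Clusters are encoded by \emph{covers}, partial assignments that leave some variables free~\cite{BZ,MMW}. Physicists test the prediction against two kinds of instability~\cite{MMZ,MPR}, and both have counterparts among our contraction estimates. Two further ideas from physics are essential here. One is that planting a solution can be ``quiet''~\cite{KZ}. The other is the correspondence between reconstruction on trees and the 1RSB equations with Parisi parameter one~\cite{MM}.

\subsection{Other rigorous work}
The interpolation method~\cite{FL,PT} underlies the upper bounds in~\cite{AV,DSS}. Panchenko~\cite{Pan} expresses $\rk$ by a variational formula with arbitrarily many levels of symmetry breaking, and asks whether one level suffices. Building on~\cite{Car,OAI2}, he also shows that satisfying almost all clauses is essentially as hard as satisfying all of them. This fact lets us ignore $o(N)$ defects throughout.

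We take the color code for covers from~\cite{CP}, and the idea of conditioning on deep neighborhood types from~\cite{CP,DSS}. The planting argument goes back to~\cite{AC}. The cavity analysis of a planted model follows Coja-Oghlan, Krzakala, Perkins and Zdeborov\'a~\cite{CKPZ}, who treat models in which all variables have the same prior; the pinning lemma is from~\cite{CKPZ,Mon}. The entropy count is of the kind used in~\cite{BBS,BC}, and the gap in the distances between solutions is that of~\cite{ACR,MMoZ}. Our two measures of information are the Bhattacharyya parameter of coding theory~\cite{RU} and a one-sided variant of the symmetrized entropy of~\cite{KF}.

The previous lower bounds for $k=3$ come from algorithms~\cite{HS,KKL}. Theorem~\ref{thm:three} instead uses an increment in the number of variables, as in~\cite{ASS}, and a comparison of clauses of different lengths through frozen variables, as in~\cite{Car,OAI1}.

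\section{Outline}\label{sec:outline}

\subsection{Survey Propagation}\label{sec:SP}
Put $K=k-1$ and $\tau=kr/2$. Given a law $\mu$ on $[0,1)$, let $\eta$ be a product of $K$ independent samples from $\mu$. Let $A,\bar A$ be disjoint index sets with independent $\Po(\tau)$ sizes, and let the $\eta_b$ be independent copies of $\eta$. Set
\begin{equation}\label{eq:SP}
\begin{gathered}
\pi=\prod_{b\in A}(1-\eta_b),\qquad\bar\pi=\prod_{b\in\bar A}(1-\eta_b),\qquad Z=\pi+\bar\pi-\pi\bar\pi,\\
R=\frac{(1-\pi)\bar\pi}Z,\qquad\bar R=\frac{\pi(1-\bar\pi)}Z,\qquad R^*=\frac{\pi\bar\pi}Z.
\end{gathered}
\end{equation}
Here $\bar A$ represents the clauses containing a given literal and $A$ those containing its negation. The numbers $R,\bar R,R^*$ are the probabilities that the literal is frozen to false, frozen to true, or free. Survey Propagation maps $\mu$ to the law of the \emph{survey} $R$. With independent $R_1,\dots,R_k\sim\mu$, the \emph{complexity} of $\mu$ is
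\[
\Sigma=\E\ln Z-Kr\,\E\ln(1-R_1\cdots R_k).
\]

\begin{theorem}[{\cite[Theorem 2, Proposition 3, Corollary 5]{AV}}]\label{thm:AV}
Let $k\ge4$. For $2^k\ln2-2\le r\le2^k\ln2$, the iterates of Survey Propagation started from the point mass at $1/2$ converge weakly to a fixed point $\mu_r$. Its complexity $\Sigma(r)$ is continuous and strictly decreasing in $r$, and has a unique zero $\rsp$ in this interval. We have $\rk\le\rsp$, and $\rsp>2^k\ln2-1$ for $k\ge8$.
\end{theorem}

For $k=3$ the number $\rsp$ is defined in the same way on $[4.20,4.28]$. Let $\OPT$ be the least number of clauses of $\PHI$ that an assignment violates.

\begin{theorem}[{\cite[Theorem 1.1]{Pan}}]\label{thm:Pan}
If $k\ge3$ and $r>\rk$, then there is $\delta>0$ such that $\OPT\ge\delta N$ w.h.p.
\end{theorem}

The theorem is stated in~\cite{Pan} for a Poisson number of clauses, which is equivalent by monotonicity. By these two results, Theorem~\ref{thm:main} follows from the next statement.

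\begin{proposition}\label{prop:main}
If $k\ge8$, $2^k\ln2-1\le r\le2^k\ln2$ and $\Sigma(r)>0$, then $\E[\OPT]=o(N)$.
\end{proposition}

\subsection{Planting a cover}
We draw a cover with the local statistics of Survey Propagation, and then a formula that fits it. This planted formula is almost satisfiable. It is close to $\PHI$ if an observer who sees it learns nothing about the cover beyond what the surveys already say.

The observer's posterior marginals satisfy a distributional recursion with independent inputs. This is the advantage over the second moment method, where one must control every conceivable overlap: we need only averages over a random tree, so atypical neighborhoods need no special treatment.

A first moment bound shows that two samples from the posterior are either far apart or very close. In the close case the recursion forces them to coincide almost everywhere, which is impossible because $\Sigma>0$. In the far case it forces the posterior marginals to equal the surveys.

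\subsection{Preliminaries and notation}
Except in Section~\ref{sec:three}, we assume the hypotheses of Proposition~\ref{prop:main} and write $\mu=\mu_r$ and $\Sigma=\Sigma(r)$. Let
\[
m_n=\E R^n,\qquad q=m_1,\qquad p_*=\E R^*=1-2q,\qquad\lambda_0=\tau2^{-K}\in[0.689k,k\ln2],\qquad\lambda=\tau q^K .
\]
We write $\eta^-$ for a product of $K-1$ independent surveys, and $H$ for entropy. Numerical bounds are evaluated at $k=8$, where $\tau\le710$; each of them only improves as $k$ grows.

We use two facts about Poisson families. First, $\E\prod_{b\in A}\phi(\eta_b)=\exp(\tau\E[\phi(\eta)-1])$. Second, the expectation of a sum over $b\in A$ is $\tau$ times the expectation of the term of one extra, independent clause (Mecke's formula). If a clause with parameter $\eta$ is added to $A$, and the index $0$ marks the values without it, then
\begin{equation}\label{eq:add}
Z=Z_0(1-\eta\bar R_0),\quad1-R=\frac{(1-\eta)(1-R_0)}{1-\eta\bar R_0},\quad1-\bar R=\frac{1-\bar R_0}{1-\eta\bar R_0},\quad R^*=\frac{(1-\eta)R^*_0}{1-\eta\bar R_0}.
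\end{equation}

\begin{lemma}\label{lem:mom}
The fixed point $\mu$ satisfies the following bounds.
\begin{enumerate}
\item $\E\frac R{1-R}\le\E\frac{\bar\pi}\pi\le1.081$, \ $m_2\le0.271$, \ $m_3\le0.1602$, \ and \ $\tau\sum_{n\ge2}m_n^K\le0.08$.
\item $p_*\le0.58\cdot2^{-k}$, \ $K\lambda_0p_*\le0.09$, \ and \ $\lambda\ge0.678k$.
\item $\E\frac{\eta^-}{1-\eta^-}\le1.03\cdot2^{1-K}$ \ and \ $\E\big(\frac{\eta^-}{1-\eta^-}\big)^2\le2\cdot4^{1-K}$.
\end{enumerate}
\end{lemma}

The factor graph of $\PHI$ converges locally to the Galton--Watson tree in which a variable has $\Po(\tau)$ child clauses of each sign and a clause has $K$ child variables. Generations count variables. Give each variable an independent survey $R^0\sim\mu$, and compute its survey $R^{s+1}$ from the surveys $R^s$ of the next generation by \eqref{eq:SP}. Let $\logit R=\ln\frac R{1-R}$ and $\dist(R,R')=\min\{1,|\logit R-\logit R'|\}$, with $\dist(0,0)=0$.

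\begin{lemma}\label{lem:stab}
Compute the root survey from independent $\mu$-distributed surveys in generation $j$. For $v$ in that generation, let $D_v$ be the supremum of the distance between two root surveys obtained by changing the survey of $v$. Then $\E\sum_vD_v^2=O(2^{-j})$. Moreover, at the root $\dist(R^{\ell+1},R^\ell)\to0$ in probability as $\ell\to\infty$.
\end{lemma}

Both lemmas are proved in Appendix~\ref{sec:app}. Finally, a \emph{channel} assigns an output distribution to each input. Two channels are \emph{equivalent} if they produce the same law of the posterior distribution of the input.

\section{Colors, types and planting}

\subsection{The color code}
Cut each edge of the factor graph into a variable half-edge and a clause half-edge. A \emph{star} is a vertex with its half-edges. A half-edge carries two bits: $w=1$ says that its literal is frozen to false, and $u=1$ says that its clause forces the literal. The allowed pairs $(w,u)$ are \emph{red} $\rot=(0,1)$, \emph{yellow} $\y=(1,0)$ and \emph{cyan} $\cy=(0,0)$.

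To color a variable star with parameters $(\eta_b)$, draw independent $u_b\sim\Be(\eta_b)$, conditioned on there being no two half-edges of opposite signs with $u=1$. Set $w_b=1$ if and only if some half-edge of the opposite sign has $u=1$. If there is a red half-edge, the variable is \emph{frozen} to the value $x_v\in\{0,1\}$ that makes its literal true. Otherwise it is \emph{free}, and $x_v=*$.

To color a clause star with parameters $R_1,\dots,R_k$, draw independent $w_j\sim\Be(R_j)$, conditioned on not all being $1$, and set $u_j=\prod_{i\ne j}w_i$.

In both cases the color of a half-edge has the law
\begin{equation}\label{eq:p}
p(R,\eta)=\frac{\big(\eta(1-R),\ R(1-\eta),\ (1-R)(1-\eta)\big)}{1-R\eta}\qquad\text{on }(\rot,\y,\cy).
\end{equation}
At a variable, $R$ is computed by \eqref{eq:SP} from the other half-edges. At a clause, $\eta$ is the product of the other surveys. The weights factorize, so
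\begin{equation}\label{eq:markov}
\text{given the color of one half-edge, the law of the other colors does not involve its parameter.}
\end{equation}

\subsection{Types}
Fix $\eps>0$, an integer $\ell\ge1/\eps$ and a grid in $\mathbb R$. Give each edge $e$ of $\PHI$ an independent sample $R^0_e$ from $\mu$, with its logit rounded to the grid; zero stays zero. Let $\eta^s_e$ be the product of the $R^s_f$ over the other edges $f$ of the clause. Compute $R^{s+1}_e$ by \eqref{eq:SP} from the $\eta^s_f$ on the other edges of the variable. The \emph{type} of $e$, and of its two halves, is
\[
t=(\vec R,\vec\eta)=\big((R^s_e)_{s\le\ell+1},(\eta^s_e)_{s\le\ell}\big).
\]
The type of a star lists the types of its half-edges and, for a variable, their signs. There are countably many types. Their frequencies converge in probability to those on the tree, where $\vec R$ and $\vec\eta$ are independent.

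By induction on $s$, every type-preserving perfect matching of the half-edges reproduces all types. Hence, given the stars, $\PHI$ is a uniformly random type-preserving matching $G_0$. From now on the stars are known.

Let $\Delta_t=|\logit R^{\ell+1}-\logit R^\ell|$, with $\Delta_t=0$ if both surveys vanish. By Lemma~\ref{lem:stab} we can choose $\ell$, and then the grid, so that as $\eps\to0$ the law of $R^\ell$ tends to $\mu$ and $\Delta_t\to0$ in probability. Lemma~\ref{lem:side} will ask for a further increase of $\ell$ and refinement of the grid. We always let $N\to\infty$ first, and $\oeps$ denotes a quantity that does not depend on $N$ and vanishes as $\eps\to0$.

\subsection{The planted formula}
Color all stars independently, using the parameters $\eta^\ell_e$ at variables and $R^\ell_e$ at clauses. A half-edge of type $t$ then has the color law $p_t=p(R^\ell,\eta^\ell)$ at a clause and $p'_t=p(R^{\ell+1},\eta^\ell)$ at a variable. By \eqref{eq:p} we have $p_t\le e^{\Delta_t}p'_t$.

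We remove the discrepancy by thinning. Let $\vartheta_t=(1-\eps)e^{-\Delta_t}$. Independently given the colors, flag each half-edge of type $t$ and color $z$ as \emph{active} with probability
\begin{equation}\label{eq:flag}
\vartheta_t\ \text{ at a clause},\qquad\vartheta_t\,p_t(z)/p'_t(z)\le1-\eps\ \text{ at a variable}.
\end{equation}
If $\vartheta_t=0$, no half-edge of type $t$ is active. On both sides a half-edge is active with probability $\vartheta_t$, and its color then has the law $p_t$. Let $X$ consist of all colors and flags, and let $x\in\{0,1,*\}^N$ be the resulting states.

Let $G^\circ$ be a uniformly random maximum matching of active variable half-edges to active clause half-edges of the same type and color. It misses $o(N)$ active half-edges w.h.p. Match the leftover half-edges uniformly within their types. The resulting perfect matching $G$ is the \emph{planted formula}.

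\subsection{The observer}
Hide each edge of $G^\circ$ independently with probability $\eps$, and call its other edges \emph{visible}. An active half-edge that is not on a visible edge is \emph{open}. The observation $\cO$ consists of the flags, the visible edges, and the colors of $\Theta$ independent uniformly random stars, where $\Theta$ is uniform on $\{0,\dots,\lfloor\ln N\rfloor\}$.

Let $\nu_h$ be the posterior law of the color of $h$ given $\cO$. For each type $t$ with $\vartheta_t>0$ and each side, form the empirical distribution of the $\nu_h$ over the open half-edges. We obtain a random element of a countable product of compact spaces.

Consider an element $\Lambda=(\Lambda_t,\hat\Lambda_t)_t$ of this product, with $\Lambda_t$ for variables and $\hat\Lambda_t$ for clauses, all of mean $p_t$. It defines channels: on input $z$, the channel $\Lambda_t$ outputs $\nu$ with law $\nu(z)\Lambda_t(d\nu)/p_t(z)$, and likewise for $\hat\Lambda_t$. In the \emph{star experiment} we draw a star from the limiting distribution, and color and flag it. Then, independently with probability $1-\eps$, we pass the color of each active half-edge through the channel of its type on the opposite side. We observe the star type, the flags and the outputs.

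Call $\Lambda$ a \emph{fixed point} if the following holds. For an active half-edge of type $t$, the posterior of its color, given the star type, the flags and the outputs on the \emph{other} half-edges, has the law $\Lambda_t$ at a variable and $\hat\Lambda_t$ at a clause. For the star experiment at a variable $v$, and for a random edge type $t$, put
\[
\omega(\Lambda)=\E\sum_{i\in\{0,1\}}\pr[x_v=i\mid\text{observations}]^2,\qquad\cI(\Lambda)=\E\Big[\vartheta_t\int\|\nu-p_t\|_1\,\Lambda_t(d\nu)\Big].
\]

\begin{proposition}\label{prop:cav}
Every sequence $N\to\infty$ has a subsequence along which the empirical distributions converge in law to a random fixed point $\Lambda$. If $X^0,X^1$ are independent samples from the posterior, then the fraction of variables with $x^0_v=x^1_v\ne*$ converges jointly to $\omega(\Lambda)$.
\end{proposition}

\begin{proposition}\label{prop:gap}
There is $\kappa>0$ such that for small $\eps$, almost surely,
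\begin{equation}\label{eq:gap}
\omega(\Lambda)\le0.6\qquad\text{or}\qquad1-0.16/k-2p_*-\oeps\le\omega(\Lambda)\le2q-\kappa.
\end{equation}
\end{proposition}

\begin{proposition}\label{prop:couple}
Along the same subsequence, $\limsup\E[\OPT]/N\le2kr\,\E\cI(\Lambda)+\oeps$.
\end{proposition}

These three statements are proved in Section~\ref{sec:post}, and the next one in Section~\ref{sec:fix}.

\begin{proposition}\label{prop:rigid}
Uniformly over all fixed points $\Lambda$ that satisfy \eqref{eq:gap}, we have $\cI(\Lambda)=\oeps$.
\end{proposition}

\begin{proof}[Proof of Proposition~\ref{prop:main}]
Start from a sequence that realizes $\limsup\E[\OPT]/N$. By Propositions~\ref{prop:cav}--\ref{prop:rigid} this limit is $\oeps$. It does not depend on $\eps$, so it is zero.
\end{proof}

\section{The posterior}\label{sec:post}

\subsection{The cavity argument}

\begin{lemma}\label{lem:pin}
For fixed $d$, the posterior of the colorings of $d$ independent uniformly random stars is within expected total variation distance $o(1)$ of the product of its marginals.
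\end{lemma}
\begin{proof}
Let $a_j$ be the expected posterior entropy of the coloring of a random star when $\Theta=j$. This sequence is non-increasing, and $a_0=O(1)$. By the chain rule, the expected Kullback--Leibler divergence from the product is $\E\sum_{i<d}(a_\Theta-a_{\Theta+i})=O(d^2/\ln N)$. Apply Pinsker's inequality.
\end{proof}

The same conclusion holds for any selection of stars whose density with respect to the uniform one is uniformly integrable. In particular, it holds for the stars of random open half-edges of given types.

\begin{proof}[Proof of Proposition~\ref{prop:cav}]
A convergent subsequence exists by compactness. The limit has means $p_t$ because the color frequencies among open half-edges are concentrated.

Fix a star type, its flags, and a set $\{h_1,\dots,h_d\}$ of its active half-edges. Choose $v$ uniformly among the stars with these data whose visible half-edges are exactly $h_1,\dots,h_d$. Obtain $\cO^-$ by hiding these edges as well. Edges are hidden independently, and the number of stars with any given data is concentrated. Therefore, up to $o(1)$ in total variation, $(X,\cO^-)$ has the law of $(X,\cO)$, and $v$ is uniform among the stars of its type and flags that have no visible edge. These stars are exchangeable, apart from the $\Theta$ revealed ones, and the frequencies of their colorings are concentrated. So the posterior of the coloring of $v$ given $\cO^-$ is asymptotically its law given its type and flags.

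Given $X$ and $\cO^-$, the partners $h'_i$ of the $h_i$ are asymptotically independent and uniform among the open half-edges of the right type and color. Relative to a uniform choice among the open half-edges of the right types $t_i$, they have the bounded density
\begin{equation}\label{eq:lik}
(1+o(1))\prod_{i\le d}\frac{\mathbf1\{X_{h_i}=X_{h_i'}\}}{p_{t_i}(X_{h_i})},
\end{equation}
where $X_h$ is the color of $h$. By Lemma~\ref{lem:pin}, the colorings of $v$, of the $h_i'$ and of one further random open half-edge $h''$ are asymptotically independent given $\cO^-$.

Now apply Bayes' formula with \eqref{eq:lik}. The posterior of $h''$ changes by $o(1)$, so $\cO$ and $\cO^-$ have the same empirical distributions in the limit. Given these, the coloring of $v$ and the posteriors of the $h_i'$ under $\cO^-$ have the joint law of the star experiment. The posterior of $v$ given $\cO$ is asymptotically the posterior in that experiment.

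Average over the data of the star. Given $\Lambda$, the posterior of a random open half-edge then has the law prescribed by the star experiment. By definition it also has the law $\Lambda_t$ or $\hat\Lambda_t$. Thus $\Lambda$ is almost surely a fixed point.

The same argument for two stars at once shows that $N^{-1}\sum_v\sum_{i\in\{0,1\}}\pr[x_v=i\mid\cO]^2$ converges to $\omega(\Lambda)$. This is the conditional mean of the fraction in the statement. Its conditional variance vanishes by Lemma~\ref{lem:pin}.
\end{proof}

\subsection{The overlap gap}
Let $\pr_0[\cO]$ be the probability that $G_0$ contains the visible edges of $\cO$.

\begin{lemma}\label{lem:typ}
There is a set of \emph{typical} pairs $(X,\cO)$, of probability $1-o(1)$, with the following properties.
\begin{enumerate}
\item $\pr[X,\cO]\le\pr_0[\cO]e^{-(\Sigma-\oeps)N}$. The sum of $\pr_0[\cO]$ over the $\cO$ in typical pairs is at most $e^{\oeps N}$.
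\item There are $(p_*+\oeps)N$ free variables. They can be given values so that the resulting assignment $\sigma$ violates $\oeps N$ clauses under every matching that contains the visible edges.
\item Given $\cO$, each $x$ and each $\sigma$ comes from at most $e^{\oeps N}$ typical $X$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Let $H_v,H_a,H_e$ be the expected entropies of the coloring of a variable star, of a clause star and of \eqref{eq:p}, with independent incoming surveys of law $\mu$. By the law of large numbers, $\pr[X]\le\exp(-N(H_v+rH_a-\oeps))$ w.h.p.

Given $X$ and the leftover half-edges, $G$ is uniform among the matchings that respect four classes within each type: the three colors and the leftovers. Hence $\pr[G\mid X]/\pr[G_0=G]$ is at most a product of multinomial coefficients. W.h.p.\ this product is at most $\exp(N(krH_e+\oeps))$.

The probability of a variable coloring is $Z^{-1}\prod_b\eta_b^{u_b}(1-\eta_b)^{1-u_b}$. That of a clause coloring is $(1-\prod_jR_j)^{-1}\prod_jR_j^{w_j}(1-R_j)^{1-w_j}$. The numerator of \eqref{eq:p} has one factor of each kind. Both stars have the marginals \eqref{eq:p}, so these factors cancel in
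\[
H_v+rH_a-krH_e=\E\ln Z+r\,\E\ln(1-R_1\cdots R_k)-kr\,\E\ln(1-R\eta)=\Sigma .
\]
Summing over the $G$ that contain the visible edges gives the first bound. For the second, w.h.p.\ only $\oeps N$ half-edges are not on visible edges. Thus each matching is compatible with at most $e^{\oeps N}$ typical observations.

(2) Call a clause \emph{intact} if all its edges are visible. The \emph{residual graph} consists of the free variables and the intact clauses without a literal that is true under $x$. Such a clause has no red edge, so it has at least two cyan edges, and these lead to free variables.

As $\eps\to0$, the local limit of $(G,X)$ tends to the tree, colored downwards with surveys that satisfy \eqref{eq:SP} exactly. In particular, the fraction of free variables tends to $p_*$. On that tree let $\phi_n$ be the probability, given the surveys, that the root is free and starts a downward residual path through $n$ more variables. A clause $b$ of a free root has a cyan parent edge. Therefore
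\[
\phi_{n+1}\le R^*\sum_{b\in A\cup\bar A}\frac1{1-\eta_b}\sum_{j\le K}\phi_{n,j}\prod_{i\ne j}(1-\bar R_i),
\]
where $i,j$ range over the children of $b$. By \eqref{eq:add}, $R^*/(1-\eta_b)\le R_0^*/(1-\eta^-)$ with $\eta^-=\prod_{i\ne j}R_i$. Mecke's formula and Lemma~\ref{lem:mom} give
\[
\E\phi_{n+1}\le2\tau Kp_*\Big((1-q)^{K-1}+\E\frac{\eta^-}{1-\eta^-}\Big)\E\phi_n\le8.2\,K\lambda_0p_*\,\E\phi_n\le0.74\,\E\phi_n .
\]
So the residual components on the tree are finite.

Let $B$ contain every variable with a half-edge that does not lead visibly to an intact clause. Add to $B$ all residual components that contain such a variable or a cycle. By the above, w.h.p.\ $B$ has size and total degree $\oeps N$. Each remaining component is a tree whose clauses have at least two free variables, and is therefore satisfiable. This yields $\sigma$.

(3) The state $x$ determines the colors in intact clauses, and only $\oeps N$ half-edges lie elsewhere. It remains to recover $x$ from $\sigma$. There are $e^{\oeps N}$ choices for $B$ and $x|_B$. Given these, consider the sets $U$ of variables outside $B$ with the following property. Each $v\in U$ provides the only $\sigma$-true literal of an intact clause whose other variables are in $U$ or are frozen members of $B$.

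The set of frozen variables outside $B$ has this property, because of their red edges. We claim that no such $U$ contains a free variable. Indeed, the clause of a free $v\in U$ is residual, so it has a second edge to a free member of $U$. Different $v$ have different clauses. These variables and clauses thus span at least as many edges as vertices, which gives a residual cycle outside $B$, a contradiction. So the frozen variables outside $B$ form the largest such $U$, and this determines $x$.
\end{proof}

The expected number of pairs of assignments at Hamming distance $dN$ that each violate $\oeps N$ clauses of $\PHI$ is at most $e^{(f(d)+\oeps)N}$, where
\[
f(d)=\ln2+H(d)+r\ln\big(1-2^{1-k}+2^{-k}(1-d)^k\big).
\]

\begin{lemma}\label{lem:f}
We have $f(d)<0$ for $0.16/k\le d\le0.4$.
\end{lemma}
\begin{proof}
Put $y=(1-d)^k$. Use $\ln(1-s)\le-s-s^2/2$, $(2-y)^2\ge4(1-y)$ and $r2^{-k}\ge\ln2-2^{-k}$ to obtain
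\[
f(d)\le\ln2-r2^{-k}+H(d)-r2^{-k}(1+2^{1-k})(1-y)\le0.004+H(d)-0.693(1-y).
\]
For $0.16/k\le d\le0.02$ this is at most $0.004+H(0.02)-0.693(1-e^{-0.16})<-0.0004$.

For $d\ge0.02$ it is at most $g(d)=0.004+H(d)-0.693(1-(1-d)^8)$, and $g(0.02)$ and $g(0.4)$ are both below $-0.001$. Since $d(1-d)^7$ is unimodal, $g''$ has at most two zeros, so $g'$ has at most three. The signs of $g'$ at $0+,\ 0.02,\ 0.4,\ 0.5$ are $+,-,+,-$. Hence on $[0.02,0.4]$ the function $g$ first decreases and then increases.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:gap}]
By the second bound in Lemma~\ref{lem:typ}(1), $\pr[\cO]\ge\pr_0[\cO]e^{-\oeps N}$ w.h.p. On this event, for small $\eps$, every typical $X$ satisfies
\begin{equation}\label{eq:atom}
\pr[X\mid\cO]\le e^{-\Sigma N/2},
\end{equation}
and two typical samples satisfy $\pr[X^0,X^1,\cO]\le\pr_0[\cO]e^{-\Sigma N}$.

Sum this bound over the triples whose assignments $\sigma^0,\sigma^1$ are at distance $dN$, and average over the stars. By Lemma~\ref{lem:typ} the result is at most $\exp(N(f(d)-\Sigma+\oeps))$. So by Lemma~\ref{lem:f}, w.h.p.\ $d>0.4$ or $d<0.16/k$. The fraction of variables with $x_v^0=x_v^1\ne*$ lies between $1-d-2p_*-\oeps$ and $1-d$.

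If that fraction exceeds $2q-\kappa$, then $x^0$ and $x^1$ differ in at most $3\kappa N$ places. For small $\kappa$, Lemma~\ref{lem:typ}(3) leaves at most $e^{\Sigma N/4}$ choices for $X^1$ given $X^0$ and $\cO$. By \eqref{eq:atom} this event has probability $o(1)$. Now apply Proposition~\ref{prop:cav}.
\end{proof}

\subsection{The coupling}

\begin{proof}[Proof of Proposition~\ref{prop:couple}]
Give the edges of $G^\circ$ independent uniform arrival times in $[0,1]$, the hidden edges being those that arrive after $1-\eps$. Let $\cO_s$ consist of the flags and the edges that arrive before time $s\le1-\eps$. We compare an edge $(h,h')$ of type $t$ arriving at time $s$ with a uniformly random pair of active, still unmatched half-edges of type $t$. Given $X$ and $\cO_s$, its density is asymptotically $\mathbf1\{X_h=X_{h'}\}/p_t(X_h)$, as in \eqref{eq:lik}.

At $s=1-\eps$, and given $\cO$ alone, Lemma~\ref{lem:pin} turns this density into $\sum_z\nu_h(z)\nu_{h'}(z)/p_t(z)$. Since $\nu_{h'}$ has mean $p_t$, its $L^1$ distance from $1$ is at most $\int\|\nu-p_t\|_1\Lambda_t(d\nu)$ in the limit.

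The same bound holds in expectation at earlier times $s$, given $\cO_s$. Indeed, the edges that remain at time $1-\eps$ are an independent thinning of those that remain at time $s$. So both laws of $(\cO_s,h,h')$ arise asymptotically from those of $(\cO,h,h')$ by discarding information, which cannot increase the $L^1$ distance.

The inactive half-edges form a fraction $(1-\vartheta_t)/(1-\vartheta_ts)$ of the unmatched ones, and this is $\oeps$ on average over $s$ and $t$. Hence, given $\cO_s$ and $h$, we can couple $h'$ with a uniformly random unmatched clause half-edge $h''$ of type $t$. Over all steps, the expected number of failures $h'\ne h''$ is at most $(kr\,\E\cI(\Lambda)+\oeps)N$.

Build $G_0$ alongside $G$. Maintain a type-preserving bijection $\psi$ from the unmatched clause half-edges of $G$ to those of $G_0$, initially the identity. Match $h$ to $\psi(h'')$ in $G_0$, and after a failure reset $\psi(h'')$ to $\psi(h')$. At the end, complete $G_0$ uniformly. Then $G_0$ is uniform.

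Each failure creates at most one point that $\psi$ moves. Each successful step at which the two matchings differ removes one. So the matchings differ in at most twice the number of failures, plus $\oeps N$ edges. The claim follows from Lemma~\ref{lem:typ}(2).
\end{proof}

\section{The fixed points}\label{sec:fix}

\subsection{Forgetting the other side}
The type of a variable half-edge involves both sides of its edge, so the channels of neighboring half-edges need not be independent. We first show that this dependence is negligible.

\begin{lemma}\label{lem:side}
Let $t=(\vec R,\vec\eta)$ be a random type, and let $t'=(\vec R,\vec\eta\,')$ with an independent copy $\vec\eta\,'$ of $\vec\eta$. Suppose that $\ell$ is large and the grid is fine in terms of $\eps$. Then for every fixed point $\Lambda$ the channels $\Lambda_t$ have equivalent versions $\mathcal E_t$ on one output space, with the following property. The total variation distance between $\mathcal E_t$ and $\mathcal E_{t'}$, maximized over the colors possible under both types, has expectation at most $\eps$.
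\end{lemma}
\begin{proof}
Iterate the fixed point property through $\ell+2$ generations. The resulting channel $\mathcal E_t$ draws the tree $T$ behind the half-edge, conditioned on $\vec R$. It colors and flags $T$ downwards, stopping at inactive and hidden edges, and applies the channels of $\Lambda$ in the last generation. It outputs $T$, the flags, the hidden edges and these last outputs. Showing all of $T$ adds no information about the color, as all transitions depend on types only.

Now fix $T$ and replace $\vec\eta$ by $\vec\eta\,'$. The types in the last generation do not change. By \eqref{eq:markov} the color transitions do not change, and neither do the flag probabilities at clauses. The only change is in the flag probability \eqref{eq:flag} of a variable half-edge $e$ that points away from the root. It enters through the two surveys $R_e^\ell$ and $R_e^{\ell+1}$.

By \eqref{eq:p}, the logarithm of this probability is Lipschitz in their logits, and the probability is at most $1-\eps$. So for every color, the squared Hellinger distance between the two laws of the flag is $O(1/\eps)$ times the sum of the squared distances by which these surveys move. The Hellinger affinity of the two processes is at least the product of the smallest affinities of the flags. It therefore suffices to show that the sum over $e$ of these squared Hellinger distances has small expectation.

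First use unrounded initial surveys. Seen from a half-edge $e$ in generation $j$, the root lies in generation $j$. Hence Mecke's formula and Lemma~\ref{lem:stab} bound the contribution of generation $j$ by $O(2^{-j}/\eps)$, uniformly in $\ell$. For each fixed $j$ the contribution tends to zero as $\ell\to\infty$. This is because $\Delta_e\to0$ in probability, so that both flag probabilities tend to $1-\eps$. By dominated convergence the whole sum tends to zero. For fixed $\ell$, the sum with rounded surveys converges to the unrounded one as the grid is refined.
\end{proof}

\subsection{The limit equation}
Consider a pair $(R,Y)\in[0,1)\times[0,1]$ with $R\sim\mu$ and $\E[Y\mid R]=R$. Feed independent copies of the pair into \eqref{eq:SP}. The first coordinates produce $\eta_b,\pi,\bar\pi,Z,R,\bar R,R^*$. The second coordinates produce quantities that we call $\eta^Y_b,\pi^Y,\bar\pi^Y,Z^Y,Y,\bar Y,Y^*$. Let $\E'$ be the expectation reweighted by $Z^Y/Z$, a weight whose conditional mean given the first coordinates is one. We call the pair a \emph{solution} if the output $(R,Y)$ under $\E'$ has the law of the input. Write $y_n=\E Y^n$.

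\begin{lemma}\label{lem:limit}
Let $\eps_j\to0$ and let $\Lambda_j$ be fixed points for these parameters. Then there are a subsequence and a solution $(R,Y)$ such that $\omega(\Lambda_j)\to2y_2$. If $Y=R$ almost surely, then also $\cI(\Lambda_j)\to0$.
\end{lemma}
\begin{proof}
A \emph{message} is a non-negative random vector $(R,Y_\rot,Y_\y,Y_\cy)$ in which $(Y_\rot,Y_\y,Y_\cy)$ has conditional mean $(1-R,R,1-R)$ given $R$. Identify two messages if they give the same expectation to every continuous function that is homogeneous of degree one in $Y$. After rescaling and a change of measure we may assume that $Y_\rot+Y_\y+Y_\cy=2-R$. So messages form a compact set.

Obtain a message from $\Lambda_j$ as follows. Draw a type $t$ conditioned on $\vartheta_t>0$ and $\eta^\ell>0$; this event has probability bounded away from zero. Draw $\nu\sim\Lambda_{j,t}$, put $R=R^\ell$, and multiply the likelihoods $\nu(z)/p_t(z)$ by $1-R,R,1-R$. Pass to a convergent subsequence.

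Apply the fixed point property at a variable and at its clauses. By Lemma~\ref{lem:side}, up to an error $\oeps$ we may replace the channels of the next generation by independent copies of this message. Inactive edges, hidden edges and the difference between $R^\ell$ and $R^{\ell+1}$ cause another error $\oeps$. Summing over the colorings of the two kinds of stars gives the update
\begin{gather*}
\hat Y_\rot=\prod_{i\le K}Y_{\y,i},\qquad\hat Y_\cy=\prod_{i\le K}(Y_{\y,i}+Y_{\cy,i})-\hat Y_\rot,\qquad\hat Y_\y=\hat Y_\cy+\sum_{i\le K}(Y_{\rot,i}-Y_{\cy,i})\prod_{i'\ne i}Y_{\y,i'},\\
ZY_\y=\Big[\prod_A(\hat Y_\rot+\hat Y_\cy)-\prod_A\hat Y_\cy\Big]\prod_{\bar A}\hat Y_\y,\qquad ZY_\rot=\prod_A\hat Y_\y\prod_{\bar A}(\hat Y_\rot+\hat Y_\cy),\\
ZY_\cy=ZY_\rot-\Big[\prod_A\hat Y_\y-\prod_A\hat Y_\cy\Big]\prod_{\bar A}\hat Y_\cy .
\end{gather*}
This update is continuous when the degrees are bounded and the surveys stay away from $1$. The remaining cases contribute at most a constant times their probability, since the conditional means of the outputs are at most $1$. Hence the limit message is invariant under the update. In the same way, $\omega(\Lambda_j)$ and $\cI(\Lambda_j)$ converge to the values computed from the limit message.

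Let $s=\E|Y_\rot-Y_\cy|$. Given the surveys, $\hat Y_\y$ and $\hat Y_\cy$ both have mean $1-\eta$. Telescope the last bracket, and use Mecke's formula, \eqref{eq:add} and Lemma~\ref{lem:mom}:
\[
s\le\E\sum_{b\in A}\frac{R^*}{1-\eta_b}|\hat Y_{\y,b}-\hat Y_{\cy,b}|\le\tau Kp_*\,\E\Big[\frac{\eta^-}{1-\eta^-}\Big]s\le0.19\,s.
\]
Thus $Y_\rot=Y_\cy$. Normalize so that $Y_\y+Y_\cy=1$, and put $Y=Y_\y$. The update becomes $ZY_\y=(1-\pi^Y)\bar\pi^Y$ and $ZY_\cy=\pi^Y$, whose sum is $Z^Y$. So $(R,Y)$ is a solution.

The posterior of the state of a variable is $(Y,\bar Y,Y^*)$ under $\E'$, which gives the limit $2y_2$. If $Y=R$, the limit channel carries no information.
\end{proof}

\subsection{High overlap}

\begin{lemma}\label{lem:high}
If a solution satisfies $2y_2\ge1-0.16/k-2p_*$, then $y_2=q$.
\end{lemma}
\begin{proof}
Define
\[
\alpha=2\,\E\frac{\sqrt{\pi^Y\bar\pi^Y}}Z=2\,\E'\sqrt{(1-Y)(1-\bar Y)},\qquad\chi=2\tau\,\E\big[\sqrt{1-\eta}-\sqrt{1-\eta^Y}\,\big].
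\]
With $\xi=\sqrt{\pi\bar\pi}$ we have $Z\ge\xi(2-\xi)$, and hence
\begin{equation}\label{eq:Z}
2/Z\le1/\xi+1.
\end{equation}
Given the surveys, $\sqrt{1-\eta^Y}$ has mean at most $\sqrt{1-\eta}$. The product formula therefore gives $\alpha\le e^{-\chi}+e^{-\chi-\lambda}$.

Write $(1-\sqrt{1-y})^2=\sum_{n\ge2}\gamma_ny^n$. The $\gamma_n$ lie in $[0,1/4]$ and sum to one, and $\chi=\tau\sum_{n\ge2}\gamma_n(y_n^K-m_n^K)$. By Lemma~\ref{lem:mom},
\begin{equation}\label{eq:alpha}
\alpha\le1.03\exp\Big(-\tau\sum_{n\ge2}\gamma_ny_n^K\Big).
\end{equation}
We bound the sum in two ways.

First, H\"older's inequality gives $y_n\ge q(y_2/q)^{n-1}$. The hypothesis implies that $\zeta=(y_2/q)^K$ is at least $1-K(0.16/k+p_*)/(1-p_*)\ge0.83$. Hence
\[
\tau\sum_{n\ge2}\gamma_ny_n^K\ge\lambda\,\frac{1-\sqrt{1-\zeta}}{1+\sqrt{1-\zeta}}\ge0.416\lambda\ge0.28k .
\]
So $\alpha\le\alpha_0=1.03e^{-0.28k}$, and $\alpha_0\le\min\{0.11,1/K\}$.

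Second, $\sqrt{1-Y}+\sqrt{1-\bar Y}\le1+\sqrt{(1-Y)(1-\bar Y)}$ gives $2\,\E\sqrt{1-Y}\le1+\alpha/2$. Thus
\[
\sum_{n\ge2}\gamma_ny_n=2-q-2\,\E\sqrt{1-Y}\ge(1-\alpha)/2 .
\]
By Jensen's inequality and \eqref{eq:alpha}, the function $\varphi(\alpha)=\ln\alpha+\lambda_0(1-\alpha)^K$ satisfies $\varphi(\alpha)\le\ln1.03$.

On $(0,1/K]$ this function is unimodal, because $\alpha\varphi'(\alpha)$ decreases. Let $\alpha_1=e^{-0.58k}$. We have $(1-\alpha_0)^K\ge0.44$, $(1-\alpha_1)^K\ge0.93$ and $\lambda_0\ge0.689k$. So $\varphi$ exceeds $\ln1.03$ at both $\alpha_0$ and $\alpha_1$, and hence between them. Consequently $\alpha<\alpha_1$.

Finally, let
\[
\beta=\E\sqrt{Y(1-Y)}=\E\Big[\frac{\sqrt{\pi^Y\bar\pi^Y}}Z\sqrt{1-\pi^Y}\Big]\le\frac\alpha2 .
\]
Use $\sqrt{1-\pi^Y}\le\sum_{b\in A}\sqrt{\eta_b^Y}$, Mecke's formula and \eqref{eq:add}. Then use $\sqrt{1-\eta^Y}\le\sum_i\sqrt{1-Y_i}$. This yields
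\[
\beta\le\frac{\tau\alpha}2\,\E\frac{\sqrt{\eta^Y(1-\eta^Y)}}{1-\eta}\le\frac{\tau K\alpha}2\Big((\E\sqrt Y)^{K-1}+\E\frac{\eta^-}{1-\eta^-}\Big)\beta .
\]
Since $\E\sqrt Y\le q+\beta\le(1+\alpha)/2$, we obtain $\beta\le2.1K\lambda_0\alpha_1\beta\le0.8\beta$. Thus $Y\in\{0,1\}$ almost surely, and $y_2=q$.
\end{proof}

\subsection{Low overlap}

\begin{lemma}\label{lem:low}
If a solution satisfies $y_2\le0.3$, then $Y=R$ almost surely.
\end{lemma}
\begin{proof}
Put $L(y)=-\ln(1-y)$. We first check that $\E L(Y)<\infty$. The output satisfies $L(Y)\le\sum_{b\in A}L(\eta^Y_b)$, and $L(\eta^Y)\le\min_iL(Y_i)$. Adding a clause to $A$ multiplies the weight $Z^Y/Z$ by at most $1/(1-\bar R_0)$, whose mean is at most $2.1$. So $I_T=\E\min\{L(Y),T\}$ satisfies, for every $s_0>0$,
\[
I_T\le2.1\tau\int_0^T\pr[L(Y)>s]^K\,ds\le2.1\tau\big(s_0+\pr[L(Y)>s_0]^{K-1}I_T\big).
\]
Now $\pr[Y=1]\le4\,\E(Y-\frac12)^2<0.21$ and $2.1\tau\cdot0.21^{K-1}<0.13$. For large $s_0$ this bounds $I_T$ uniformly in $T$.

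Hence $J=\E[(Y-R)L(Y)]=\E[(Y-R)(L(Y)-L(R))]$ is finite and non-negative, and it vanishes only if $Y=R$. For the output, $L(Y)=\ln Z^Y-\ln\pi^Y$ and $L(\bar Y)=\ln Z^Y-\ln\bar\pi^Y$. By symmetry,
\begin{equation}\label{eq:J}
2J=\E'[(R^*-Y^*)\ln Z^Y]+2\,\E'\sum_{b\in A}(Y-R)L(\eta_b^Y).
\end{equation}

The first term is not positive. To see this, condition on the surveys and expand
\[
Z^Y=\sum_u\prod_b(\eta_b^Y)^{u_b}(1-\eta_b^Y)^{1-u_b}
\]
over the vectors $u$ that do not have ones in both $A$ and $\bar A$. This writes $\E'$ as a mixture of product measures $\E_u$. The first term in \eqref{eq:J} equals $R^*(\E'\ln Z^Y-\E_{u=0}\ln Z^Y)$. Each $\eta^Y_b$ is stochastically smallest under $u=0$, and $Z^Y$ decreases in each $\eta_b^Y$. The claim follows.

For the second term, $(Y-R)Z^Y=(1-R)Z^Y-\pi^Y$ is affine in each $\eta_{b}^Y$. Condition on the surveys and on $\eta_b^Y$. The mean of $(Y-R)Z^Y/Z$ is then $(1-R)(1-\bar R)(\eta_b^Y-\eta_b)/(1-\eta_b)$. By Mecke's formula and \eqref{eq:add},
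\[
J\le\tau\,\E[W(\eta)\hat J],\qquad W(\eta)=\E_0\frac{(1-R_0)(1-\bar R_0)}{(1-\eta\bar R_0)^2},\qquad\hat J=\E[(\eta^Y-\eta)L(\eta^Y)\mid R_1,\dots,R_K],
\]
where $\E_0$ averages over $(R_0,\bar R_0)$. The function $W$ is convex, with $W(0)\le\frac14\E(1+R^*)^2\le0.252$ and $W(1)=\E[\pi/\bar\pi]\le1.081$. Hence $W(\eta)\le0.252+0.83\eta$.

Write $y_{n,i}=\E[Y_i^n\mid R_i]$ and $J_i=\E[(Y_i-R_i)L(Y_i)\mid R_i]$. Expanding $L$ and telescoping gives
\[
\hat J=\sum_{n\ge1}\frac1n\Big(\prod_iy_{n+1,i}-\prod_iR_iy_{n,i}\Big)\le\sum_{j\le K}J_j\prod_{i<j}R_i^2\prod_{i>j}y_{2,i}.
\]
In the $j$th term, bound $\eta$ by $\prod_{i\ne j}R_i$. Note that $\E[RY^2]\le m_3+y_2-m_2\le m_3+0.3-q^2\le0.212$. Therefore
\[
J\le\tau\sum_{j=0}^{K-1}\Big(0.252\cdot0.271^j\,0.3^{K-1-j}+0.83\cdot0.161^j\,0.212^{K-1-j}\Big)J\le0.88\,J .
\]
For $k=8$ the two geometric sums are below $0.00385$ and $0.000323$. Raising $k$ by one multiplies the coefficient by at most $\frac94\cdot\frac87\cdot0.3<1$, if $\tau$ is replaced by its upper bound $k2^{k-1}\ln2$. Thus $J=0$.
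\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:rigid}]
Otherwise there are $\eps_j\to0$ and fixed points $\Lambda_j$ that satisfy \eqref{eq:gap}, with $\cI(\Lambda_j)$ bounded away from zero. Lemma~\ref{lem:limit} yields a solution in which $Y$ is not almost surely equal to $R$. It satisfies either $y_2\le0.3$ or $1-0.16/k-2p_*\le2y_2<2q$. The first case contradicts Lemma~\ref{lem:low}, and the second contradicts Lemma~\ref{lem:high}.
\end{proof}

For $k\le7$ the gap given by $f$ is too narrow for the estimates of this section.

\section{Clauses of length three}\label{sec:three}

\begin{proof}[Proof of Theorem~\ref{thm:three}]
Let $r=32/9$. Consider a formula on $n$ variables with $\Po(a)$ clauses of length three and $\Po(b)$ clauses of length two, all literals being independent and uniform. Let $F_n(a,b)$ be the expected minimum number of violated clauses. Let $Q$ be the fraction of the $2n$ literals that are false under every optimal assignment.

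A further random clause of length $j$ raises the minimum by one with probability $Q^j$, and otherwise leaves it unchanged. Hence $\partial_aF_n=\E Q^3$ and $\partial_bF_n=\E Q^2$. Fix $b\ge1$, and let $g_j(n)$ be the value of $\E Q^j$ at $a=rn$.

Give the last variable a uniformly random value. With probability $g_1(n)$ this raises the minimum by at least one. What remains is a formula of the same kind on $n-1$ variables, apart from $O(b/n)$ clauses in expectation. Its two means are $r(n-1)-2r$ and $b+\frac32r$, up to $O(b/n)$. Thus
\[
F_n(rn,b)+g_1(n)\le F_{n-1}\big(r(n-1)-2r,\ b+\tfrac32r\big)+O(b/n).
\]
Changing the two means by $O(1)$ changes the law of the formula by $O(n^{-1/2}+b^{-1/2})$ in total variation. It changes $\E Q^j$ by no more than that. Consequently
\[
F_n(rn,b)-F_{n-1}(r(n-1),b)\le-g_1(n)+\tfrac32rg_2(n-1)-2rg_3(n-1)+O(b^{-1/2}+n^{-1/2}+b/n).
\]
For our choice of $r$,
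\[
Q-\tfrac32rQ^2+2rQ^3=Q\big(1-\tfrac83Q\big)^2\ge0 .
\]
Summing over $n\le N$ gives $F_N(rN,0)\le F_N(rN,b)\le O(Nb^{-1/2})+o(N)$. Since $b$ is arbitrary, $\E[\OPT]=o(N)$ at density $32/9$. Theorem~\ref{thm:Pan} completes the proof.
\end{proof}

\appendix
\section{Proofs of Lemmas~\ref{lem:mom} and~\ref{lem:stab}}\label{sec:app}

\begin{proof}[Proof of Lemma~\ref{lem:mom}]
Let $\Gamma=1.72^{1/K}\le1.081$. Consider the laws with
\[
\E\frac R{1-R}\le\Gamma,\qquad\frac{1-0.58\cdot2^{-k}}2\le\E R\le\frac12 .
\]
This class contains the point mass at $1/2$ and is closed under weak limits. We show that Survey Propagation preserves it, so that it contains $\mu$. The stated bounds appear along the way.

Let $c_n=\max_{0\le s\le1}s^{n-1}(1-s)=(n-1)^{n-1}/n^n\le1/(e(n-1))$. For an input in the class, $m_n\le\Gamma c_n$. Evaluating the terms with $n\le5$ and bounding the rest gives
\[
\sum_{n\ge2}(4c_n)^7\le1.03,\qquad\sum_{n\ge2}(2c_n)^6\le0.017,\qquad\sum_{n\ge2}(n-1)(4c_n)^6\le1.12 .
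\]
The last two bounds yield (3), because the two expectations there are $\sum_{n\ge1}m_n^{K-1}$ and $\sum_{n\ge2}(n-1)m_n^{K-1}$. The first bound yields
\[
\tau\sum_{n\ge2}m_n^K\le1.72\cdot1.03\cdot2k2^{-k}\ln2\le\ln\Gamma\le0.08 .
\]
For the output, $R/(1-R)\le\bar\pi/\pi$, and the product formula gives $\E[\bar\pi/\pi]=\exp(\tau\sum_{n\ge2}m_n^K)\le\Gamma$.

Next, $\lambda\ge k(\ln2-2^{-k})(1-0.58K2^{-k})\ge k\ln2-0.12\ge0.678k$. By \eqref{eq:Z}, the output satisfies
\[
\E R^*\le\tfrac12\E\sqrt{\pi\bar\pi}+\tfrac12\E[\pi\bar\pi]\le\tfrac12\big(e^{-\lambda}+e^{-2\lambda}\big)\le0.58\cdot2^{-k}.
\]
By symmetry $\E R=(1-\E R^*)/2$, so the output lies in the class.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:stab}]
Let $b$ be a clause of the root, and write $\eta_b=R_1\eta^-$. By \eqref{eq:add}, $(1-\eta_b)|\partial R/\partial\eta_b|$ equals $(1-R)(1-\bar R)$ for $b\in A$ and $R(1-R)$ for $b\in\bar A$. Both are at most $(1+R_0^*)^2/4$. So $R$ is Lipschitz in $R_1$ with constant $\frac14(1+R_0^*)^2\eta^-/(1-\eta^-)$, which is independent of the subtree behind $R_1$.

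Let $S_j=\E\sum_vD_v^2$, and let $U_j$ be the same sum with $|R-R'|$ in place of $\dist$. Mecke's formula and Lemma~\ref{lem:mom} give
\[
U_{j+1}\le2\tau K\cdot\frac{1+15p_*}{16}\cdot2\cdot4^{1-K}\,U_j\le U_j/3 .
\]

We have $\logit R=\ln(1/\pi-1)+\ln\bar\pi$. Fix $0<\delta<1$. If $b\in\bar A$, or if $\pi_0\le1-\delta$, then $\logit R$ is Lipschitz in $R_1$ with constant $\delta^{-1}\eta^-/(1-\eta^-)$. In the remaining case it is $1$-Lipschitz in $\logit R_1$. Hence
\[
S_{j+1}\le O(\delta^{-2})U_j+\tau K\,\pr[\pi>1-\delta]\,S_j .
\]
As $\delta\to0$ the probability tends to $\exp(-\tau\pr[R>0]^K)$, and $\pr[R>0]\ge q^2/m_2\ge0.9$. So the coefficient of $S_j$ is below $1/2$ for small $\delta$, which proves the first claim.

Given the first $\ell$ generations of the tree, $R^\ell$ and $R^{\ell+1}$ are the same function of two independent families of $\mu$-distributed surveys in generation $\ell$. The Efron--Stein inequality yields $\E(R^{\ell+1}-R^\ell)^2\le U_\ell\to0$. Both surveys have the law $\mu$ on $[0,1)$, and $\mu((0,\delta)\cup(1-\delta,1))\to0$ as $\delta\to0$. Therefore $\dist(R^{\ell+1},R^\ell)\to0$ in probability.
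\end{proof}

\end{document}
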